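# Negatively pinched Kähler metrics and finite type: the Bracci–Gaussier–Zimmer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bracci, Gaussier and Zimmer conjectured that a smoothly bounded pseudoconvex domain in $\mathbb C^n$ has a complete Kähler metric with negatively pinched bisectional curvature near the boundary if and only if it has finite type. We prove the "only if" part in every dimension, with a sharp constant: if $-b\le \mathrm{Bis}\le -a<0$, then the D'Angelo type is at most $b/a$. We prove the "if" part in $\mathbb C^2$ and for convex domains. It fails for general domains when $n\ge3$. We also show that strictly $3/4$-pinched holomorphic sectional curvature forces strong pseudoconvexity, and that $3/4$ is optimal.

## 1. Introduction

Write $\mathrm{Bis}$ and $H$ for the holomorphic bisectional and sectional curvatures of a Kähler metric, and $\delta(z)=\operatorname{dist}(z,\partial\Omega)$. Throughout, $n\geq2$. The D'Angelo type of a smooth boundary $\{\rho=0\}$ at $p$ is
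$$\sup_\gamma\ \operatorname{ord}_0(\rho\circ\gamma)/\operatorname{ord}_0(\gamma-p),$$
the supremum being over nonconstant holomorphic germs with $\gamma(0)=p$.

Bracci, Gaussier and Zimmer [BGZ] posed two problems.

**Conjecture.** A bounded pseudoconvex domain with $C^\infty$ boundary has a complete Kähler metric with pinched negative bisectional curvature near the boundary if and only if it has finite type.

**Question.** Suppose a bounded domain with $C^k$ boundary, $k>2$, has a complete Kähler metric with $H\to-c<0$ at the boundary. Is it strongly pseudoconvex?

### Previous results

Yang [Ya] proved that the polydisc has no complete Kähler metric with negatively pinched bisectional curvature. For **convex** domains, [BGZ] proved that such pinching near the boundary excludes boundary discs and implies finite type. They also answered the Question for convex $C^{2,\alpha}$ domains, allowing an unspecified pinching tolerance that depends on $n$ and $\alpha$. This extended work of Zimmer [Zi]. Related characterizations for finite type domains in $\mathbb C^2$ appear in [A1]. For $k=2$ the answer is negative, by an example of Fornæss and Wold [FW].

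Recently Qin [Q] proved that a $C^{2,\alpha}$ boundary point of a bounded pseudoconvex domain is strongly pseudoconvex if the squeezing function tends to $1$ along the normal. That hypothesis supplies almost surjective embeddings into the ball, which curvature bounds do not supply, and the theorem gives no uniform gap.

Negatively pinched metrics were known to exist on strongly pseudoconvex domains (see [KY] near the boundary and [Ba] globally) and on Thullen domains [Bl]. On real-analytic pseudoconvex domains in $\mathbb C^2$, [A2] constructs complete metrics with the one-sided bound $\mathrm{Bis}\le-1$.

### New results

**Theorem A.** Let $\Omega\subset\mathbb C^n$ be a bounded domain with a complete Kähler metric $g$ of bounded curvature. Suppose that $\partial\Omega$ is $C^1$ in an open set $U$ and that
$$-b\le \mathrm{Bis}\le -a<0\quad\text{on }\Omega\cap U.$$
Let $p\in\partial\Omega\cap U$. Then:

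1. $\Omega$ is pseudoconvex near $p$, and $\partial\Omega\cap U$ contains no nonconstant holomorphic disc.
2. For every $\sigma<a/b$ there is $c>0$ such that $|V|_{g,z}\ge c\,\delta(z)^{-\sigma}|V|$ for all $V\in\mathbb C^n$ and all $z\in\Omega$ near $p$.
3. If $\partial\Omega$ is $C^\infty$ near $p$, its D'Angelo type at $p$ is at most $b/a$.

Bounded curvature is automatic if $\mathrm{Bis}$ or $H$ is pinched outside a compact set.

**Theorem B.** Let $\Omega$ be a bounded domain with a complete Kähler metric of bounded curvature. Suppose that near $p\in\partial\Omega$ the boundary is $C^{2,\alpha}$, $0<\alpha\le1$, or $C^4$. Put $\tau=2+\alpha$ or $\tau=4$ respectively. Then $p$ is strongly pseudoconvex if either of the following holds near $p$:

- $-b\le\mathrm{Bis}\le-a<0$ with $b/a<\tau$;
- $-B\le H\le-A<0$ with $A/B>\frac12+\frac1\tau$.

In particular, the Question has a positive answer. The thresholds in Theorem B are optimal in every dimension, and Theorem A(3) is sharp for every even type (Section 6).

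**Theorem C.** Let $\Omega$ be a smoothly bounded domain of finite type, either pseudoconvex in $\mathbb C^2$ or convex in $\mathbb C^n$, with Bergman kernel $K$. Then
$$\varphi(z)=\int_\Omega\frac{|K(z,w)|^2}{K(w,w)}\,dV(w)$$
is the potential of a complete Kähler metric with pinched negative bisectional curvature on all of $\Omega$.

Hence **the Conjecture is true in $\mathbb C^2$ and for convex domains, and its "only if" part is always true.** Section 8 shows that the "if" part fails for each $n\ge3$. That obstruction is essentially known [FR, BG], and we include it to complete the picture.

### Method

We start from the key idea of Bracci and Fornæss [BF, Lemma 2.10 and Theorem 2.11]. They renormalize a map at points approaching the boundary, control the Jacobian of the renormalized maps, and conclude by normal families that the images cover a fixed ball. We apply this to inward translations, with quasi-coordinates in place of ball automorphisms. If the metric were too small in the normal direction, the covering conclusion would put a boundary point inside $\Omega$. A plurisubharmonic function then transfers growth from the normal direction to all directions.

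Rescaled translations go back to Bedford and Pinchuk [BP], and growth exponents along normals were used by Zimmer [Zi]. Qin [Q] also uses a semigroup of rescaled translations, after first excluding boundary discs by normalizing the conormal along them.

## 2. Tools

In Sections 2–5 we assume the hypotheses of Theorem A. Put $\theta=a/b$, and let $\mathbb B$ be the unit ball. We write $|\cdot|_z$ for the $g$-norm of vectors and covectors at $z$, and $|\cdot|$ for the Euclidean norm.

**(S) Schwarz lemma.** By Ahlfors' lemma, there is $C_S\ge1$ such that every holomorphic map $\Phi$ from a ball $\{|w|<r\}$ into $\Omega\cap U$ satisfies
$$|d\Phi_w\xi|_{\Phi(w)}\le C_S|\xi|/(r-|w|).$$

Let $W\Subset U$ be a coordinate ball. The Kobayashi metric of $\Omega\cap W$ dominates both a multiple of $g$ and the Kobayashi metric of $W$. So each component of $\Omega\cap W$ is complete hyperbolic, hence pseudoconvex.

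**(Q) Quasi-coordinates.** By Shi [Sh], $g$ is uniformly equivalent to a Kähler metric whose curvature has bounded covariant derivatives of all orders. By Wu–Yau [WY, Theorem 9], there are therefore $C_Q\ge1$ and local biholomorphisms $F_z:2\mathbb B\to\Omega$, one for each $z\in\Omega$, such that
$$F_z(0)=z,\qquad C_Q^{-1}|\xi|\le|(dF_z)_w\xi|_{F_z(w)}\le C_Q|\xi|.$$
We use three consequences.

- A path from $z$ of $g$-length $\ell<1/(2C_Q)$ has a unique lift by $F_z$ starting at $0$, of Euclidean length at most $C_Q\ell$. Indeed, the length bound keeps every partial lift in $\frac12\mathbb B$ and lets it be continued. Lifts of a continuous family of such paths vary continuously, and continuous lifts of holomorphic maps are holomorphic.
- Since $\Omega$ is bounded, the $F_z$ form a normal family and $|F_z(w)-z|\le C|w|$.
- If $z_j\to\partial\Omega$, every limit of the $F_{z_j}$ takes values in $\partial\Omega$. This follows from completeness, since $F_{z_j}(w)$ stays at bounded $g$-distance from $z_j$.

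**(P) A plurisubharmonic function.** If $V$ is a nonvanishing holomorphic vector field and $\lambda$ a nonvanishing holomorphic $1$-form on an open subset of $\Omega\cap U$, then
$$\log|V|_z+\theta\log|\lambda|_z\quad\text{is plurisubharmonic.}$$
Indeed, the curvature inequality for holomorphic sections of the tangent and cotangent bundles gives
$$\partial_X\bar\partial_X\log|V|_z^2\ge a|X|_z^2,\qquad \partial_X\bar\partial_X\log|\lambda|_z^2\ge-b|X|_z^2 .$$

### Adapted coordinates

Holomorphic coordinates $z=(x_1+iy_1,z')$ centred at $p\in\partial\Omega\cap U$ are *adapted* if locally
$$\Omega=\{\varrho>0\},\qquad \varrho=x_1-\psi(y_1,z'),\qquad \psi\in C^1,\quad \psi(0)=0,\quad d\psi(0)=0.$$
Then $\varrho$ is comparable to $\delta$ near $p$.

Given such coordinates, fix $W=\{|z|<4r_0\}\Subset U$, with $r_0<1$, on which $|d\psi|\le\frac12$. Replacing $F_z(w)$ by $F_z(rw)$ for one fixed small $r$, and enlarging $C_Q$, we arrange that
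$$F_z(2\mathbb B)\subset\{|z|<r_0\}\quad\text{for all }z\in\Omega\text{ near }p.$$
Applying (S) to Euclidean balls gives, for $z\in\Omega$ with $|z|<3r_0$,
$$|V|_z\le C|V|/\varrho(z),\qquad |\lambda|_z\ge c\,\varrho(z)|\lambda|. \tag{2.1}$$

Let $e=(1,0,\dots,0)$ and $S_\kappa=\{\zeta\in\mathbb C:|\operatorname{Im}\zeta|\le\kappa\operatorname{Re}\zeta\}$. If $\zeta\in S_\kappa$ and $|\partial\psi/\partial y_1|\le1/(2\kappa)$ on the segment $[z,z+\zeta e]\subset W$, then
$$\varrho(z+\zeta e)\ge\varrho(z)+\tfrac12\operatorname{Re}\zeta. \tag{2.2}$$

Put $C_0=C_SC_Q$. Whenever $F_z(\mathbb B)+\zeta e\subset\Omega\cap W$, we have
$$|V|_{z+\zeta e}\le C_0|V|_z,\qquad |\lambda|_z\le C_0|\lambda|_{z+\zeta e} \tag{2.3}$$
for all constant $V$ and $\lambda$. The first inequality is (S) applied to $F_z+\zeta e$, which has the same differential as $F_z$. The second is its dual. By (2.2), both hold when $z$ is near $p$, $\zeta\in S_1$ and $|\zeta|\le r_0$.

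## 3. The normal direction

**Proposition 3.1.** In adapted coordinates there is $c>0$ such that, for all $z\in\Omega$ near $p$,
$$|e|_z\ge\frac{c}{\varrho(z)\log(1/\varrho(z))}.$$

*Proof.* Suppose not. Then there are $z_j\to p$ such that, with $t_j=\varrho(z_j)$ and $L_j=\log(1/t_j)$,
$$\varepsilon_j:=t_jL_j|e|_{z_j}\to0.$$
Write $F_j=F_{z_j}$.

**Step 1: renormalizing the translations.** Fix $T>1$. For $\zeta\in S_1$ with $|\zeta|\le T$, for $|w|\le\frac12$, and for $j$ large, consider the path
$$s\mapsto z_j+st_j\zeta e,\quad\text{followed by}\quad s\mapsto F_j(sw)+t_j\zeta e\qquad(0\le s\le1).$$
It lies in $\Omega\cap W$ by (2.2). By (2.3) and (S), its length is at most $C_0|\zeta|\varepsilon_j/L_j+2C_S|w|$.

Put $C_1=2C_QC_0$ and $r_1=1/(4C_1)$. For $|w|<r_1$ and large $j$, the path lifts by $F_j$. The endpoint $G_j(\zeta,w)\in\frac12\mathbb B$ of the lift is continuous in $(\zeta,w)$, holomorphic in the interior, and satisfies
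$$F_j(G_j(\zeta,w))=F_j(w)+t_j\zeta e, \tag{3.1}$$
$$|G_j(\zeta,w)|\le C_1\big(|\zeta|\varepsilon_j/L_j+|w|\big). \tag{3.2}$$

For $|w|<r_1/(2C_1)$, $|\zeta|+|\zeta'|\le T$ and large $j$, we also have
$$G_j(\zeta',G_j(\zeta,w))=G_j(\zeta+\zeta',w). \tag{3.3}$$
Both sides lift the same map on a connected parameter set, and they agree at the origin.

The radius $r_1$ does not depend on $T$. So a diagonal subsequence converges to a holomorphic map $G$ on $\operatorname{int}S_1\times r_1\mathbb B$. It satisfies $|G|\le\frac12$, $G(\zeta,0)=0$, and (3.3).

**Step 2: the Jacobian.** The function $J_j=\det dF_j$ has no zeros. Cauchy's estimates give $|J_j|<C$ on $\mathbb B$, while (Q) and (2.1) give $|J_j(0)|\ge ct_j^n$. Thus $\log(C/|J_j|)$ is positive and pluriharmonic, with value $O(L_j)$ at $0$. Harnack's inequality yields
$$\big|\log|J_j(w)|-\log|J_j(0)|\big|\le CL_j|w|\qquad(|w|\le\tfrac12).$$
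By (3.1),
$$\det d_wG_j(\zeta,0)=J_j(0)/J_j(G_j(\zeta,0)).$$
By (3.2), $L_j|G_j(\zeta,0)|\to0$. Hence $\Lambda(\zeta):=d_wG(\zeta,0)$ satisfies $|\det\Lambda|\equiv1$.

**Step 3: the limit is the identity.** The matrix function $\Lambda$ is bounded, by Cauchy's estimates. By Step 2, so is $\Lambda^{-1}$. Also $\Lambda(\zeta+\zeta')=\Lambda(\zeta)\Lambda(\zeta')$. Therefore $\Lambda(\zeta+k)\Lambda(k)^{-1}$ is independent of the large integer $k$, and it extends $\Lambda$ to a bounded entire function equal to $I$ at $0$. So $\Lambda\equiv I$.

We now use Cartan's argument. Suppose $G(1,w)=w+P(w)+\cdots$, where $P$ is the first nonzero homogeneous term of degree at least two. Then (3.3) gives $G(k,w)=w+kP(w)+\cdots$ for every positive integer $k$. This contradicts $|G|\le\frac12$. Hence $G(1,\cdot)=\mathrm{id}$.

**Step 4: covering.** Since $G_j(1,\cdot)\to\mathrm{id}$ locally uniformly, for large $j$ there is $w_j$ with $G_j(1,w_j)=0$. By (3.1),
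$$z_j-t_je=F_j(w_j)\in\Omega.$$
But $\varrho(z_j-t_je)=0$, a contradiction. ∎

## 4. From the normal direction to all directions

Call $z\in\Omega$ *$(\kappa,r)$-good* if, for all $\zeta,\zeta'\in S_\kappa$ of modulus at most $r$,
$$z+\zeta e\in\Omega\quad\text{and}\quad F_{z+\zeta e}(\mathbb B)+\zeta'e\subset\Omega\cap W.$$
In that case (2.3) compares the points $z+\zeta e$ and $z+(\zeta+\zeta')e$. It is essential that the constant $C_0$ does not depend on $\kappa$.

**Proposition 4.1.** Let $E\subset\Omega$. Suppose that for every $\kappa$ there is $r>0$ such that all $z\in E$ with $|z|<r$ are $(\kappa,r)$-good. Then for every $\sigma<\theta$ there is $c>0$ such that
$$|V|_z\ge c\,\varrho(z)^{-\sigma}|V|$$
for all $V$ and all $z\in E$ near $p$.

*Proof.* Fix $R>3$, to be chosen at the end. Put $\kappa=R^2$ and $N=R^2+3$. Take the corresponding $r\le r_0$, and put $x_0=r/(2N)$.

Let $z\in E$ be close to $p$, and write $t=\varrho(z)$ and $L=\log(1/t)$. Let $|V|=1$. Below, $O(1)$ may depend on $R$ but not on $z$ or $V$.

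At any point, the smallest $g$-norm of a Euclidean unit covector is the reciprocal of the largest $g$-norm of a Euclidean unit vector. So we can choose a constant covector $\lambda$ with
$$|\lambda|=1,\qquad |\lambda|_{z+Rte}\le1/|e|_{z+Rte}.$$
Define
$$f(\zeta)=\log|V|_{z+\zeta e},\qquad h(\zeta)=\log|\lambda|_{z+\zeta e}.$$
By (2.3), Proposition 3.1 and (2.1),
$$\begin{aligned}
f(x)&\le f(0)+O(1) &&(0\le x\le Rt),\\
h(x)&\le-L+\log L+O(1) &&(0\le x\le Rt),\\
h(x)&\ge-L-O(1) &&(0\le x\le Nt).
\end{aligned}\tag{4.1}$$

Consider the half-disc $\Pi=\{\operatorname{Re}\zeta>2,\ |\zeta-2|<R^2\}$. The harmonic measure of its circular arc at the point $R$ is
$$\omega=\frac4\pi\arctan\frac{R-2}{R^2}\le\frac2R.$$
For $\zeta\in\overline\Pi$, the numbers $\zeta$, $\zeta-1$ and $N-\zeta$ lie in $S_\kappa$. For $\zeta$ on the diameter, so does $3-\zeta$. All have modulus at most $2N$. Thus for $0<x\le x_0$, goodness and (2.3) give

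- $f(x\zeta)\le f(x)+\log C_0$ on $\partial\Pi$;
- $h(x\zeta)\le h(3x)+\log C_0$ on the diameter;
- $h(x\zeta)\le h(Nx)+\log C_0$ on the arc.

By (P), $f+\theta h$ is subharmonic. Since $\theta\le1$, we obtain
$$f(Rx)+\theta h(Rx)\le f(x)+\theta\big[(1-\omega)h(3x)+\omega h(Nx)\big]+2\log C_0. \tag{4.2}$$

Integrate (4.2) over $[t,x_0]$ against $dx/x$, using the identity
$$\int_t^{x_0}\big(u(\mu x)-u(\nu x)\big)\frac{dx}x=\int_{\mu t}^{\nu t}u\,\frac{dx}x-\int_{\mu x_0}^{\nu x_0}u\,\frac{dx}x .$$
The integrals at scale $x_0$ are $O(1)$, because the points involved stay in a fixed compact subset of $\Omega$. Therefore
$$\int_t^{Rt}f\,\frac{dx}x\ge-\theta\int_{3t}^{Rt}h\,\frac{dx}x+\theta\omega\int_{3t}^{Nt}h\,\frac{dx}x-2L\log C_0-O(1).$$
Inserting (4.1) and dividing by $\log R$ gives
$$f(0)\ge\frac{\theta\log(R/3)-\theta\omega\log(N/3)-2\log C_0}{\log R}\,L-\log L-O(1).$$
The coefficient of $L$ tends to $\theta$ as $R\to\infty$. Choose $R$ so that it exceeds $\sigma$. ∎

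## 5. Proof of Theorem A

### Part (1)

Pseudoconvexity was proved in Section 2. Suppose $\partial\Omega\cap U$ contains a nonconstant disc. Then it contains a locally closed complex submanifold of positive dimension. Choose one, $M$, of the **largest** possible dimension $k$.

Take adapted coordinates at a point of $M$. The tangent space of $M$ there is a complex subspace of $\{x_1=0\}$, so it lies in $\{z_1=0\}$. We can therefore straighten $M$ while keeping the coordinates adapted:
$$z=(z_1,s,z''),\quad s\in\mathbb C^k,\qquad M=\{z_1=0,\ z''=0\}.$$

**Step 1: we may assume $\partial\psi/\partial y_1=0$ on $M$.** For smooth boundaries this normalization is classical; compare [BeF]. We give a proof for $C^1$ boundaries.

Put $\vartheta(s)=\arctan\frac{\partial\psi}{\partial y_1}(0,s,0)$, and shrink the neighbourhood so that $|\vartheta|<\pi/8$. Since $\psi(0,s,0)=0$, as $t\downarrow0$ we have
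$$\varrho(t\exp w,s,0)=t\,|\exp w|\,\frac{\cos(\operatorname{Im}w+\vartheta(s))}{\cos\vartheta(s)}+o(t), \tag{5.1}$$
locally uniformly in $(w,s)$.

We claim that $\vartheta$ is pluriharmonic. Otherwise, on some small closed affine disc $\Delta$ in $s$-space, it differs from the harmonic extension of its boundary values. Suppose it is larger at some point. By approximation there are a holomorphic polynomial $P$ on $\Delta$ and a small $\varepsilon>0$ such that $v=\vartheta-\operatorname{Im}P$ satisfies
$$|v|<\varepsilon\text{ on }\partial\Delta,\qquad |v|<\pi/2\text{ on }\Delta,\qquad \max_\Delta v>\varepsilon.$$
For a fixed small $t$, consider the discs
$$\Delta\ni s\mapsto\big(t\exp(i\beta-P(s)),\,s,\,0\big),\qquad 0\le\beta\le\pi/2-\varepsilon.$$
By (5.1), all their boundaries lie in $\Omega$, the first disc lies in $\Omega$, and the last does not. This contradicts the continuity principle for the pseudoconvex set $\Omega\cap W$. If instead $\vartheta$ is smaller at some point, use negative $\beta$. The claim follows.

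Write $\vartheta=\operatorname{Im}P_0$ with $P_0$ holomorphic and $P_0(0)=0$. Replace $z_1$ by $z_1\exp P_0(s)$. The new coordinates are adapted, and by (5.1), $\partial/\partial y_1$ is tangent to $\partial\Omega$ along $M$. This completes Step 1.

Fix $W$ and the $F_z$ for these coordinates. Now $\psi(y_1,s,0)=o(|y_1|)$ uniformly for $|s|\le r_0$. Hence, for every $\kappa$,
$$(\zeta,s,0)\in\Omega\quad\text{for }|s|\le r_0\text{ and all small }\zeta\in S_\kappa\setminus\{0\}. \tag{5.2}$$

**Step 2: if $\zeta_j\to0$ in $S_\kappa\setminus\{0\}$, every limit $F$ of the $F_{\zeta_je}$ takes values in $M$.** By (5.2) and (S), the maps $s\mapsto(\zeta_j,s,0)$ are uniformly Lipschitz for $g$ on $\{|s|<r_0/2\}$. Lifting radial paths gives holomorphic maps $\chi_j$ from a fixed ball in $\mathbb C^k$ to $\frac12\mathbb B$ with
$$\chi_j(0)=0,\qquad F_{\zeta_je}(\chi_j(s))=(\zeta_j,s,0).$$
A limit $\chi$ satisfies $F(\chi(s))=(0,s,0)$. Thus $dF_0$ has rank at least $k$.

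On the other hand, $F$ takes values in $\partial\Omega\cap U$. Applying the rank theorem at a point of maximal rank, the choice of $k$ shows that $dF$ has rank at most $k$ everywhere.

So $F$ has constant rank $k$ near $0$. It maps a small neighbourhood of $0$ onto a $k$-dimensional manifold that contains the germ of $M$, and hence coincides with that germ. By the identity theorem, the $z_1$ and $z''$ components of $F$ vanish identically.

**Step 3: contradiction.** By Step 2 and normality, the sets $F_{\zeta e}(\mathbb B)$ approach $M\cap\{|z|\le r_0\}$ uniformly as $\zeta\to0$ in $S_\kappa\setminus\{0\}$. By Step 1, there is therefore $r>0$ such that $|\partial\psi/\partial y_1|\le1/(2\kappa)$ within distance $r$ of $F_{\zeta e}(\mathbb B)$, whenever $\zeta\in S_\kappa$ and $0<|\zeta|\le2r$.

By (5.2) and (2.2), the normal segment $E=\{te:0<t<r_0\}$ satisfies the hypothesis of Proposition 4.1. Hence $|\partial/\partial s_1|_{te}\to\infty$ as $t\to0$. But (S), applied to $s\mapsto(t,s,0)$, bounds this norm by $C_S/r_0$. This contradiction proves (1).

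### Part (2)

Take adapted coordinates at $p$. If $z_j\to p$, every limit of the $F_{z_j}$ takes values in $\partial\Omega\cap U$, so it is constant by (1). Thus $F_z(\mathbb B)$ shrinks to $p$ as $z\to p$. Since $d\psi$ is continuous and vanishes at $0$, (2.2) shows that $E=\Omega$ satisfies the hypothesis of Proposition 4.1. This proves (2).

### Part (3)

This is a special case of the following lemma.

**Lemma 5.1.** Let $\gamma$ be a holomorphic germ with $\gamma(0)=p$ and $\operatorname{ord}_0(\gamma-p)=k<\infty$. If $|\varrho(\gamma(s))|\le C|s|^N$ for some real $N>0$, then $N/k\le b/a$.

*Proof.* For small $r$, the disc $s\mapsto\gamma(s)+2Cr^Ne$, $|s|<r$, lies in $\Omega\cap U$, and $\varrho\le3Cr^N$ on it. At $s=r/2$, part (2) and (S) give
$$c\,r^{-N\sigma}r^{k-1}\le2C_S/r.$$
Letting $r\to0$ gives $N\sigma\le k$ for every $\sigma<a/b$. ∎

## 6. Strong pseudoconvexity and sharpness

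The next lemma is a polarization argument of a classical kind.

**Lemma 6.1.** If $-B\le H\le-A<0$ at a point and $2A>B$, then $-B\le\mathrm{Bis}\le-(A-B/2)$ there.

*Proof.* By the Kähler symmetries, there is a Hermitian quadratic form $q$ on the symmetric square of the tangent space with $q(XY)=-R(X,\bar X,Y,\bar Y)$. Let $X,Y$ be unit vectors. Averaging $q((X+\zeta Y)^2)\ge A|X+\zeta Y|_g^4$ over $|\zeta|=1$ gives
$$q(X^2)+q(Y^2)+4q(XY)\ge4A.$$
So $q(XY)\ge A-B/2>0$.

For the other bound, multiply $Y$ by a phase so that $\langle X,Y\rangle$ is real. Put $Z=(X+Y)/2$ and $Z'=(X-Y)/2$. Then $Z\pm iZ'$ are unit vectors, and $(Z\pm iZ')^2=XY\pm2iZZ'$. The parallelogram law gives $q(XY)+4q(ZZ')\le B$. Finally, $q(ZZ')\ge0$ by the first part. ∎

*Proof of Theorem B.* By Lemma 6.1, the second hypothesis implies the first. By Theorem A, the Levi form is semidefinite near $p$. Suppose it has a null vector at $p$. Choose adapted coordinates $(z_1,s,z'')$, $s\in\mathbb C$, in which that vector is $\partial/\partial s$.

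In the $C^{2,\alpha}$ case, $\psi(0,s,0)=\operatorname{Re}(c_2s^2)+O(|s|^{2+\alpha})$. The curve $\gamma(s)=(c_2s^2,s,0)$ satisfies $\varrho\circ\gamma=O(|s|^{2+\alpha})$. Lemma 5.1 gives $b/a\ge2+\alpha$, a contradiction.

In the $C^4$ case, a change $z_1\mapsto z_1-c_2s^2-c_3s^3$ gives
$$\psi(0,s,0)=\operatorname{Re}(cs^2\bar s)+O(|s|^4).$$
At the boundary point with $y_1=0$ and $z''=0$, there is a complex tangent vector $\partial/\partial s+O(|s|^2)e$. The Levi form of $-\varrho$ on it equals $2\operatorname{Re}(cs)+O(|s|^2)$. Nonnegativity forces $c=0$. Lemma 5.1, applied to $\gamma(s)=(0,s,0)$, gives $b/a\ge4$, again a contradiction. ∎

Theorem B also removes convexity from Zimmer's gap theorem [Zi, Theorem 1.7]. Recall that the squeezing function $s_\Omega(z)$ is the supremum of those $r$ for which some injective holomorphic $f:\Omega\to\mathbb B$ has $f(z)=0$ and $r\mathbb B\subset f(\Omega)$.

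**Corollary 6.2.** There is $\varepsilon=\varepsilon(n,\alpha)>0$ such that every bounded domain in $\mathbb C^n$ with $C^{2,\alpha}$ boundary and with $s_\Omega\ge1-\varepsilon$ outside a compact set is strongly pseudoconvex.

*Proof.* The function $s_\Omega$ has a positive lower bound, so the Bergman metric is complete [Ye]. By [Zh, Theorem 1.1], its holomorphic sectional curvature at $z$ differs from that of the ball by at most a quantity that depends only on $n$ and $s_\Omega(z)$ and tends to $0$ as $s_\Omega(z)\to1$. Apply Theorem B. ∎

**Proposition 6.3.** For real $m\ge1$, the domain
$$E_m=\{(z,w)\in\mathbb C^{n-1}\times\mathbb C:\ |z|^2+|w|^{2m}<1\}$$
has a complete Kähler metric with
$$-2\le H\le-(1+1/m),\qquad -2\le\mathrm{Bis}\le-1/m.$$

Here $b/a=2m$ and $A/B=\frac12+\frac1{2m}$. For integer $m$, the type at the boundary points with $w=0$ is $2m$, so Theorem A(3) is sharp. The choices $m=1+\alpha/2$ and $m=2$ show that all thresholds in Theorem B are sharp.

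*Proof.* We use Calabi's ansatz. Put
$$\phi=-\tfrac1m\log(1-|z|^2),\qquad t=|w|^2\exp\phi,$$
$$x=m+\frac t{1-t},\qquad y=(x-m)(x-m+1).$$
The smooth potential $m\phi-\log(1-t)$ defines the metric
$$g=x\,\partial\bar\partial\phi+y\,|\partial\log t|^2,$$
which is positive definite also at $w=0$. It dominates the pullback of the complete metric $m\,\partial\bar\partial\phi$ of the $z$-ball. Also $|\partial\log x|_g^2\le y/x^2\le1$. So paths of finite length stay in compact sets, and $g$ is complete.

Automorphisms of the $z$-ball lift to automorphisms of $E_m$ preserving $t$ and $g$. It therefore suffices to compute at $z=0$, $w\ne0$. Up to a pluriharmonic term, the potential is $\Phi(\log t)$, with $\Phi'=x$ and $\Phi''=y$.

Use $\log w$ as the vertical coordinate, and $\phi=(|z|^2+|z|^4/2+\cdots)/m$. In a unitary frame with vertical index $v$ and horizontal indices $i,j,k,l$, the nonzero curvature components, up to symmetry, are
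$$-R_{v\bar vv\bar v}=\frac{d^2y}{dx^2}=2,\qquad -R_{i\bar jv\bar v}=\frac{d}{dx}\Big(\frac yx\Big)\delta_{ij},$$
$$-R_{i\bar jk\bar l}=\Big(\frac mx+\frac y{x^2}\Big)(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}).$$

Take a unit vector whose vertical and horizontal parts have squared norms $\mu$ and $\nu=1-\mu$. With $u=1/x\le1/m$, we get
$$-H/2=1-(m-1)\big[2mu^2\mu\nu+(u-mu^2)\nu^2\big].$$
The bracket lies between $0$ and $u-mu^2/2\le1/(2m)$. This gives the bounds on $H$, and Lemma 6.1 gives those on $\mathrm{Bis}$. ∎

**Remark.** In Theorem A, $C^1$ cannot be weakened to Lipschitz. The map $(w_1,w_2)\mapsto(w_1,w_2/\sqrt{w_1})$ sends the ball $\{|w_1-1|^2+|w_2|^2<1\}$ biholomorphically onto the bounded domain
$$\{|z_1|^2+|z_1||z_2|^2<2\operatorname{Re}z_1\}.$$
Its boundary is Lipschitz near $0$ and contains a disc in $\{z_1=0\}$ through $0$.

## 7. Proof of Theorem C

Write $K(z)=K(z,z)$, and let $\beta(z;X)$ be the Bergman length of $X$ at $z$. The symbols $\lesssim$ and $\asymp$ involve constants depending only on $\Omega$.

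### The estimates we use

Let $m$ bound the type. The following facts are due to Catlin [Ca], McNeal [M1] and Nagel–Rosay–Stein–Wainger [NRSW] in $\mathbb C^2$. For convex domains they are due to McNeal [M2, M3]; see [NPT] concerning the choice of extremal bases.

Each boundary point has a neighbourhood $U$ with a family of nonisotropic polydiscs $Q(z,t)$, for $z\in\Omega\cap U$ and small $t>0$. Each $Q(z,t)$ is the image of the unit polydisc $\mathbb D^n$ under an injective holomorphic map $\Psi_{z,t}$ with constant Jacobian and $\Psi_{z,t}(0)=z$. Put
$$v(z,t)=\operatorname{vol}Q(z,t),\qquad \|X\|_{z,t}=|(d\Psi_{z,t})_0^{-1}X|.$$

**(K1)** For $s\le t$, we have $Q(z,s)\subset Q(z,Ct)$ and $\|X\|_{z,t}\lesssim(s/t)^{1/m}\|X\|_{z,s}$. Also $v(z,2t)\asymp v(z,t)$, and $v(w,t)\asymp v(z,t)$ for $w\in Q(z,t)$. For a fixed small $c>0$, the set $\Psi_{z,\delta(z)}(c\,\mathbb D^n)$ lies in $\Omega$, and $\delta\asymp\delta(z)$ on it.

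**(K2)** $K(z)\asymp1/v(z,\delta(z))$. The Bergman and Kobayashi lengths of $X$ at $z$ are both comparable to $\|X\|_{z,\delta(z)}$.

**(K3)** For $z,w\in\Omega\cap U$, put $t=t(z,w)=\delta(z)+\delta(w)+\inf\{s:w\in Q(z,s)\}$. Then, with $\partial_X$ acting on $z$,
$$|K(z,w)|\lesssim\frac1{v(z,t)},\qquad|\partial_XK(z,w)|\lesssim\frac{\|X\|_{z,t}}{v(z,t)}.$$

We also use that $K$ is smooth on $\overline\Omega\times\overline\Omega$ off the boundary diagonal [Be, Bo], and that the Bergman metric is complete [Oh].

**Lemma 7.1.** The following hold uniformly for $z\in\Omega$.

(i) There is an injective holomorphic map $\Psi_z:\mathbb B\to\Omega$ with $\Psi_z(0)=z$ such that
$$K(\Psi_z(u))\asymp K(z)\asymp|\det(d\Psi_z)_u|^{-2}\qquad(u\in\mathbb B).$$
Moreover, $\Psi_z^*\beta$ is comparable to the Euclidean norm at $0$, and is bounded by a multiple of it on $\frac12\mathbb B$.

(ii) $|K(z,w)|\lesssim K(z)$ for all $w\in\Omega$.

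(iii) $\displaystyle\int_\Omega\frac{|\partial_XK(z,w)|^2}{K(w)}\,dV(w)\lesssim\beta(z;X)^2$.

*Proof.* Note that $1/K(w)\le\operatorname{vol}\Omega$. For $z$ in a compact subset of $\Omega$, take small Euclidean balls in (i); then (ii) and (iii) follow from the smoothness of $K$. By compactness of the boundary, it remains to treat $z\in\Omega\cap U'$, where $U'\Subset U$ is a small neighbourhood of a boundary point.

For (i), take $\Psi_z(u)=\Psi_{z,\delta(z)}(cu)$. Use (K1), (K2), and the fact that holomorphic maps do not increase Kobayashi length.

In (ii) and (iii), the points $w\notin U$ are handled by smoothness off the diagonal, since $K(z)\gtrsim1$ and $\beta(z;X)\gtrsim|X|$. For $w\in U$, (ii) follows from (K1)–(K3), since $t(z,w)\ge\delta(z)$.

For (iii), put $t_k=2^k\delta(z)$ and split $\Omega\cap U$ into the sets
$$\{w:t_k\le t(z,w)<2t_k\},\qquad k\ge0.$$
The $k$-th set lies in $Q(z,Ct_k)$, so it has volume $\lesssim v(z,t_k)$. On it,
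$$\frac1{K(w)}\asymp v(w,\delta(w))\lesssim v(z,t_k),\qquad |\partial_XK(z,w)|\lesssim\frac{2^{-k/m}\beta(z;X)}{v(z,t_k)}.$$
Its contribution is therefore $\lesssim2^{-2k/m}\beta(z;X)^2$. Summing over $k$ proves (iii). ∎

### The metric

Let $\mathcal H=L^2(\Omega,dV/K)$, and define $\Theta:\Omega\to\mathcal H$ by $\Theta(z)=K(z,\cdot)$. This map is holomorphic, because it is holomorphic into $L^2(\Omega,dV)$ and $1/K$ is bounded. We have $\varphi=\|\Theta\|_{\mathcal H}^2$, so the associated form is $|X|_g^2=\|\partial_X\Theta\|_{\mathcal H}^2$.

Fix $z$ and write $\Psi=\Psi_z$. Consider functionals
$$D=\sum_{1\le|I|\le2}c_I\,\partial_u^I\big|_{u=0},\qquad |D|^2=\sum|c_I|^2.$$

**Lemma 7.2.** Uniformly in $z$ and $D$, we have $\|D(\Theta\circ\Psi)\|_{\mathcal H}\asymp|D|$.

*Proof.* By (i) and (iii), the first derivatives of $\Theta\circ\Psi$ are uniformly bounded on $\frac12\mathbb B$. Cauchy's estimates give the upper bound.

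For the lower bound, we first construct functions with prescribed 2-jets. Put
$$h_0(w)=\frac{K(w,z)}{K(z)},\qquad h_j(w)=\frac{\partial_{\bar u_j}K(w,\Psi(u))|_{u=0}}{K(z)}-a_jh_0(w)\quad(1\le j\le n),$$
where $a_j$ is chosen so that $h_j(z)=0$. By (i), (ii) and Cauchy's estimates, these holomorphic functions are uniformly bounded on $\Omega$. Also $h_0(z)=1$ and $\|h_0\|_{L^2(dV)}^2=1/K(z)$.

The matrix $\partial_{u_i}(h_j\circ\Psi)(0)$ is the matrix of the pulled-back Bergman metric at $0$, so it is uniformly invertible. Taking linear combinations of $h_1,\dots,h_n$, we obtain a uniformly bounded holomorphic map $\mathbf h:\Omega\to\mathbb C^n$ with $\mathbf h(\Psi(u))=u+O(|u|^2)$.

On polynomials $P$ of degree at most two, consider the linear map sending $P$ to the 2-jet of $(h_0\,P(\mathbf h))\circ\Psi$ at $0$. In the monomial basis it is unitriangular with bounded entries, so its inverse is bounded. Hence there is a holomorphic function $f$ on $\Omega$ with
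$$|D(f\circ\Psi)|\ge|D|,\qquad\|f\|_{L^2(dV)}^2\lesssim1/K(z).$$
The reproducing property and the Cauchy–Schwarz inequality give
$$D_u\overline D_{u'}K(\Psi(u),\Psi(u'))=\int_\Omega|D_uK(\Psi(u),w)|^2\,dV(w)\gtrsim|D|^2K(z).$$

The function $\eta(u')=D_uK(\Psi(u),\Psi(u'))$ is antiholomorphic on $\mathbb B$, and the left side above is $\overline D\eta$. Cauchy's estimates give $|\overline D\eta|\lesssim|D|\,\|\eta\|_{L^2(\mathbb B)}$. Thus $\|\eta\|_{L^2(\mathbb B)}\gtrsim|D|K(z)$. Restricting the integral defining the $\mathcal H$-norm to $\Psi(\mathbb B)$ and using (i), we get
$$\|D(\Theta\circ\Psi)\|_{\mathcal H}^2\ge\int_{\mathbb B}|\eta|^2\,\frac{|\det d\Psi|^2}{K\circ\Psi}\,dV\gtrsim\frac{\|\eta\|^2_{L^2(\mathbb B)}}{K(z)^2}\gtrsim|D|^2.\qquad∎$$

For first-order $D$, Lemma 7.2 shows that $g$ is uniformly equivalent to the Bergman metric. So $g$ is a complete Kähler metric.

In the coordinates $u$, we have $g_{i\bar j}=\langle\partial_i(\Theta\circ\Psi),\partial_j(\Theta\circ\Psi)\rangle_{\mathcal H}$. Substituting this in the formula for the curvature tensor gives the Gauss equation at $u=0$:
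$$-R(X,\bar X,Y,\bar Y)=\min_{Z\in\mathbb C^n}\big\|(\partial_X\partial_Y-\partial_Z)(\Theta\circ\Psi)(0)\big\|_{\mathcal H}^2 .$$
By Lemma 7.2, the right side is comparable to $|X|^2|Y|^2$, and hence to $|X|_g^2|Y|_g^2$. The constants do not depend on $z$. This proves Theorem C. ∎

## 8. Failure of existence for $n\ge3$

Fornæss and Rong [FR] showed that the Kobayashi metric of a finite type domain can be far from a norm. Bracci and Gaussier [BG] observed that their example admits no globally pinched complete metric. The same mechanism excludes pinching near the boundary.

For $n\geq 3$, let
$$\Omega=\Big\{|z_1|^2+|z_2z_3|^2+|z_2|^6+|z_3|^6+\sum_{j\ge4}|z_j|^2<1\Big\}.$$
This domain is bounded and pseudoconvex with smooth real-analytic boundary, so it has finite type. Suppose it had a complete Kähler metric with $H$ negatively pinched near the boundary. Then (Q) holds, and (S) holds near the boundary.

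Let $q_t=(\sqrt{1-t},0,\dots,0)$ for small $t>0$, and let $e_j$ be the standard basis vectors. The discs $s\mapsto q_t+t^{1/6}s\,e_j$, for $j=2,3$ and $|s|<1$, lie in $\Omega$. By (S) and the triangle inequality, $|e_2+e_3|_{q_t}\le Ct^{-1/6}$.

By (Q), there is then a holomorphic map $\phi:\mathbb D\to\Omega$ with $\phi(0)=q_t$ and $\phi'(0)=r(e_2+e_3)$, where $r\ge ct^{1/6}$. We have $\phi_2\phi_3=r^2s^2+\cdots$. Averaging $|\phi_1|^2+|\phi_2\phi_3|^2<1$ over circles gives $1-t+r^4\le1$. So $c^4t^{2/3}\le t$, which is false for small $t$. Hence no such metric exists.

## References

[A1] *Asymptotic characterizations of strong pseudoconvexity on pseudoconvex domains of finite type in $\mathbb C^2$*, arXiv:2401.01170.

[A2] *Curvature of hyperbolic complex manifolds*, arXiv:2606.05452.

[Ba] O. Bakkacha, *Negative holomorphic bisectional curvature of some bounded domains*, arXiv:2407.10295.

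[BeF] E. Bedford, J. E. Fornæss, *Complex manifolds in pseudoconvex boundaries*, Duke Math. J. 48 (1981).

[BP] E. Bedford, S. Pinchuk, *Domains in $\mathbb C^2$ with noncompact groups of holomorphic automorphisms*, Mat. Sb. 135 (1988).

[Be] S. Bell, *Differentiability of the Bergman kernel and pseudo-local estimates*, Math. Z. 192 (1986).

[Bl] J. Bland, *The Einstein–Kähler metric on $\{|z|^2+|w|^{2p}<1\}$*, Michigan Math. J. 33 (1986).

[Bo] H. Boas, *Extension of Kerzman's theorem on differentiability of the Bergman kernel function*, Indiana Univ. Math. J. 36 (1987).

[BF] F. Bracci, J. E. Fornæss, *The range of holomorphic maps at boundary points*, Math. Ann. 359 (2014).

[BG] F. Bracci, H. Gaussier, *Abstract boundaries and continuous extension of biholomorphisms*, arXiv:2205.09998.

[BGZ] F. Bracci, H. Gaussier, A. Zimmer, *The geometry of domains with negatively pinched Kähler metrics*, arXiv:1810.11389.

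[Ca] D. Catlin, *Estimates of invariant metrics on pseudoconvex domains of dimension two*, Math. Z. 200 (1989).

[FR] J. E. Fornæss, F. Rong, *Estimate of the squeezing function for a class of bounded domains*, Math. Ann. 371 (2018).

[FW] J. E. Fornæss, E. F. Wold, *A non-strictly pseudoconvex domain for which the squeezing function tends to 1 towards the boundary*, Pacific J. Math. 297 (2018).

[KY] K.-T. Kim, J. Yu, *Boundary behavior of the Bergman curvature in strictly pseudoconvex polyhedral domains*, Pacific J. Math. 176 (1996).

[M1] J. McNeal, *Boundary behavior of the Bergman kernel function in $\mathbb C^2$*, Duke Math. J. 58 (1989).

[M2] J. McNeal, *Estimates on the Bergman kernels of convex domains*, Adv. Math. 109 (1994).

[M3] J. McNeal, *Invariant metric estimates for $\bar\partial$ on some pseudoconvex domains*, Ark. Mat. 39 (2001).

[NRSW] A. Nagel, J.-P. Rosay, E. M. Stein, S. Wainger, *Estimates for the Bergman and Szegő kernels in $\mathbb C^2$*, Ann. of Math. 129 (1989).

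[NPT] N. Nikolov, P. Pflug, P. J. Thomas, *On different extremal bases for $\mathbb C$-convex domains*, Proc. Amer. Math. Soc. 141 (2013).

[Oh] T. Ohsawa, *A remark on the completeness of the Bergman metric*, Proc. Japan Acad. 57 (1981).

[Q] X. Qin, *Normal limits of the squeezing function and strict pseudoconvexity*, arXiv:2611.16703.

[Sh] W.-X. Shi, *Ricci flow and the uniformization on complete noncompact Kähler manifolds*, J. Differential Geom. 45 (1997).

[WY] D. Wu, S.-T. Yau, *Invariant metrics on negatively pinched complete Kähler manifolds*, J. Amer. Math. Soc. 33 (2020); arXiv:1711.09475.

[Ya] P. Yang, *On Kähler manifolds with negative holomorphic bisectional curvature*, Duke Math. J. 43 (1976).

[Ye] S.-K. Yeung, *Geometry of domains with the uniform squeezing property*, Adv. Math. 221 (2009).

[Zh] L. Zhang, *Intrinsic derivative, curvature estimates and squeezing function*, Sci. China Math. 60 (2017).

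[Zi] A. Zimmer, *Characterizing strong pseudoconvexity, obstructions to biholomorphisms, and Lyapunov exponents*, Math. Ann. 374 (2019); arXiv:1703.01511.
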